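\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem*{namedtheorem}{\theoremname}
\newcommand{\theoremname}{}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}\begin{namedtheorem}}{\end{namedtheorem}}

\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathop{\mathbf E}}
\newcommand{\calS}{\mathcal S}
\newcommand{\bV}{\boldsymbol V}
\newcommand{\bX}{\boldsymbol X}
\newcommand{\bu}{\boldsymbol u}
\newcommand{\PO}{\mathrm{PO}}
\newcommand{\vol}{\mathrm{vol}}

\begin{document}

\title{Counting Smoothed Pareto Optima by Volume}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Take any set of solutions in $\{0,1\}^n$ and judge them by $d+1$ objectives. One objective is arbitrary. The others are linear, with independent random coefficients in $[-1,1]$ whose densities are at most $\phi$. Moitra and O'Donnell proved that the expected number of Pareto optima is at most $2(4\phi d)^{d(d+1)/2}n^{2d}$. We give a one-page proof of the stronger bound $(8\phi n^2)^d$.

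The proof writes the probability that a solution is Pareto optimal as the volume of a subset of the unit cube. It then translates that subset slightly, in the direction that favors the solution. All the translates fit in a slightly larger cube, and the pigeonhole principle limits how many of them can share a point.
\end{abstract}

\section{Introduction}

This paper gives a short proof that a randomly perturbed multiobjective binary optimization problem has few Pareto optima in expectation.

\subsection{Pareto optima and smoothed analysis}

When solutions are judged by several criteria, we can discard any solution that another one matches or beats on all of them. The solutions that remain are the \emph{Pareto optima}. Many algorithms list them, the Nemhauser--Ullmann algorithm for Knapsack~\cite{NU69} being a standard example, so their number matters. With $n$ binary variables and just two linear objectives, that number can be $2^n$.

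Smoothed analysis~\cite{ST04} asks whether such bad instances survive a little noise. In the version due to Beier and V\"ocking~\cite{BV04}, an adversary chooses the feasible set and one objective outright. For each coefficient of the other $d$ objectives, which are linear, it may choose only a probability density bounded by $\phi$.

\subsection{Previous work}

For $d=1$, Beier and V\"ocking~\cite{BV04} bounded the expected number of Pareto optimal knapsacks by $O(\phi n^4)$, and gave instances with $\phi=1$ where it is $\Omega(n^2)$. Beier, R\"oglin, and V\"ocking~\cite{BRV07} obtained $O(\phi n^2)$ for all feasible sets. R\"oglin and Teng~\cite{RT09} proved the first polynomial bound for every fixed $d$, with an exponent of order $d^{\Theta(d)}$. Moitra and O'Donnell~\cite{MO10} then proved the bound
\begin{equation}\label{eqn:MO}
2\cdot(4\phi d)^{d(d+1)/2}\cdot n^{2d},
\end{equation}
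and asked whether the factor $(\phi d)^{d(d+1)/2}$ could be lowered.

Brunsch and R\"oglin~\cite{BR15} developed their method further. For fixed $d$ they obtained $O(\phi^dn^{2d})$ when the densities are quasiconcave, and $O(\phi^{d(d+1)}n^{2d})$ in general. They also treated higher moments, integer variables, and coefficients that are fixed to zero. In the last setting their exponent on $n$ is $d^3+d^2+d$. In the other direction, a lower bound of $\Omega(\phi^dn^{d-1.5})$ is known for $d\ge2$; see~\cite{BGRR14} and the survey~\cite{Rog20}.

\subsection{Our contribution}

We prove the bound $(8\phi n^2)^d$ for all densities bounded by $\phi$. It implies~\eqref{eqn:MO} for all values of the parameters. To our knowledge, for $d\geq2$ the dependence $\phi^d$ was previously known only under the quasiconcavity assumption.

Our main point is the simplicity of the proof. The arguments of~\cite{MO10,BR15} cut objective space into boxes of side $\epsilon\to0$. An algorithm assigns a certificate to each Pareto optimum. One must then show that the optimum can be reconstructed from its certificate and part of the random input, bound the probability of the certificate using the rest of the input, and count the certificates. Our proof has no certificates, reconstruction, conditioning, induction, or limit. It consists of a change of variables, a translation, and the pigeonhole principle, and it reads the same for every $d$.

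\section{Our result and approach}

\subsection{Problem definitions}

We use the model of~\cite{MO10}.

\paragraph{Notation.} Superscripts index rows and subscripts index columns. Thus $V^i$ is the $i$th row of a matrix $V$, its entries are $V^i_j$, and the entries of a column vector $x$ are $x^j$. Vectors are compared entrywise.

\paragraph{Solutions and objectives.} Fix integers $n,d\ge1$, a set of solutions $\calS\subseteq\{0,1\}^n$, and an injective function $f\colon\calS\to\R$. Let $\bV$ be a random $d\times n$ matrix with independent entries, each taking values in $[-1,1]$ and having a density bounded by $\phi$. This forces $\phi\ge1/2$. The objectives of a solution $x$, all to be maximized, are $\bV^1x,\dots,\bV^dx$ and $f(x)$.

\paragraph{Pareto optima.} For $V\in\R^{d\times n}$, let $\PO(V)$ be the set of $x\in\calS$ such that no other $y\in\calS$ has both $Vy\ge Vx$ and $f(y)\ge f(x)$. We need only the following consequence, for $x,y\in\calS$:
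\begin{equation}\label{eqn:po}
x\in\PO(V)\ \text{ and }\ f(y)>f(x)
\quad\Longrightarrow\quad
V^i(x-y)>0\ \text{ for some } i\in[d].
\end{equation}

\subsection{Our result}

\begin{named}{Main Theorem}
\quad $\displaystyle \Ex\bigl[|\PO(\bV)|\bigr]\ \le\ (8\phi n^2)^d\ \le\ 2\cdot(4\phi d)^{d(d+1)/2}\cdot n^{2d}.$
\end{named}

The second inequality is an equality for $d=1$. For $d\ge2$ it follows from $1\le8\phi\le4\phi d$ and $d\le d(d+1)/2$. It remains to prove the first.

\subsection{Our approach}

Suppose that the inequality in~\eqref{eqn:po} always held with a margin of $\delta$. Then the points $Vx$, for $x\in\PO(V)$, would be $\delta$-separated in $[-n,n]^d$, and there would be only $O(n/\delta)^d$ of them.

Any single solution $x$ can be given this margin. Raise by $\delta$ the coefficients of the variables that $x$ sets to $1$, and lower the others by $\delta$. Then $x$ gains at least $\delta$ on every other solution, in every linear objective. Different solutions need different moves, but by linearity of expectation we may move each event ``$x$ is Pareto optimal'' separately.

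The obstacle is that the densities may be very irregular, so a small move can change the probability of an event completely. We therefore move the \emph{quantiles} of the coefficients. These are uniformly distributed, so probability becomes volume, which translation preserves. The density bound guarantees that moving a quantile by $\eta$ moves its coefficient by at least $\eta/\phi$. The only cost is that the unit cube grows to volume $(1+2\eta)^{dn}$, which is at most $e^d$ for $\eta=1/(2n)$.

\paragraph{Related ideas.} Shifting weights in favor of an optimal solution, and then comparing sizes, is the idea of Ta-Shma's proof of the Isolation Lemma~\cite{TaS15}. Faber and Harris~\cite{FH16} run that proof with the weights passed through an arbitrary increasing function. For a single objective with Gaussian coefficients, Friedlander, Kubal, Plan, and Scott~\cite{FKPS25} and Friedlander~\cite{Fri26} bound the margin of the optimum by translating each solution's cone of optimality. Counting separated objective vectors with a grid is familiar from approximate Pareto sets~\cite{PY00}, and the quantile transform is classical. With one objective the translated regions are disjoint. Our observation is that for Pareto optima they overlap no more than a grid count allows.

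\section{Outline of the proof}\label{sec:outline}

Here we state two lemmas and deduce the Main Theorem. The lemmas are proved in Sections~\ref{sec:quantile} and~\ref{sec:separation}. Set
\[
\eta=\frac1{2n},\qquad \delta=\frac{\eta}{\phi},\qquad C=\Bigl[-\frac1{2n},\,1+\frac1{2n}\Bigr]^{d\times n}.
\]

\subsection{Quantiles}

\begin{named}{Quantile Lemma}
Let $\bX$ take values in $[-1,1]$ and have a density bounded by $\phi$. There is an increasing function $q\colon\R\to\R$ such that:
\begin{enumerate}\itemsep0pt
\item[(a)] if $\bu$ is uniform on $[0,1]$, then $q(\bu)$ is distributed as $\bX$;
\item[(b)] $q(u+h)\ge q(u)+h/\phi$ for all $h\ge0$ and $u\in\R$;
\item[(c)] $|q(u)|\le1+h/\phi$ for all $h\ge0$ and $u\in[-h,1+h]$.
\end{enumerate}
\end{named}

Let $q^i_j$ be this function for the entry $\bV^i_j$. For $U\in\R^{d\times n}$, let $Q(U)$ be the matrix with entries $q^i_j(U^i_j)$. By~(a) and independence, $Q$ maps the uniform distribution on $[0,1]^{d\times n}$ to the distribution of $\bV$.

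\subsection{Regions and their translates}

For $x\in\calS$, define a Borel set $R_x$ and a $d\times n$ matrix $T_x$ by
\[
R_x=\bigl\{U\in[0,1]^{d\times n}: x\in\PO(Q(U))\bigr\},
\qquad
(T_x)^i_j=\begin{cases}+\eta&\text{if }x^j=1,\\-\eta&\text{if }x^j=0.\end{cases}
\]
The translate $R_x+T_x$ lies in $C$, and its volume is $\Pr[x\in\PO(\bV)]$.

\begin{named}{Separation Lemma}
If $x,y\in\calS$ are distinct and $U$ lies in both $R_x+T_x$ and $R_y+T_y$, then $\|Q(U)x-Q(U)y\|_\infty>\delta$.
\end{named}

\subsection{Proof of the Main Theorem}\label{sec:main}

Fix $U\in C$ and put $W=Q(U)$. By~(c), every entry of $W$ has absolute value at most $1+\delta$. For each $i$, the numbers $W^ix$ lie between the sum of the negative entries of $W^i$ and the sum of its positive entries. This interval has length at most $n(1+\delta)$. Hence the points $Wx$, for $x\in\calS$, are covered by $m^d$ closed axis-parallel cubes of side $\delta$, where
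\[
m=\lceil n(1+\delta)/\delta\rceil\le2\phi n^2+n+1.
\]
By the Separation Lemma, two solutions whose translates contain $U$ cannot have their points in the same cube. So each $U\in C$ lies in at most $m^d$ translates, and
\begin{equation}\label{eqn:volume}
\Ex\bigl[|\PO(\bV)|\bigr]=\sum_{x\in\calS}\vol(R_x+T_x)\le m^d\,\vol(C)=m^d\Bigl(1+\frac1n\Bigr)^{dn}\le(em)^d.
\end{equation}
If $n\ge3$, then $n+1\le\frac49n^2\le\frac89\phi n^2$, so $em\le\frac{26e}{9}\phi n^2<8\phi n^2$. If $n\le2$, the theorem is trivial because $|\calS|\le4\le8\phi n^2$. \qed

\section{The Quantile Lemma}\label{sec:quantile}

We take the usual quantile function and extend it linearly.

\begin{proof}[Proof of the Quantile Lemma]
The distribution function $F$ of $\bX$ is nondecreasing and $\phi$-Lipschitz, with $F(-1)=0$ and $F(1)=1$. For $u\in[0,1]$, let $q(u)$ be the least $v\in[-1,1]$ with $F(v)=u$. For $v\in[-1,1]$ we have $q(u)\le v$ if and only if $u\le F(v)$, which gives~(a). If $0\le u<u'\le1$, then $q(u)<q(u')$ and
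\[
u'-u=F(q(u'))-F(q(u))\le\phi\cdot\bigl(q(u')-q(u)\bigr).
\]
Thus $q(u)-u/\phi$ is nondecreasing on $[0,1]$. Put $q(u)=q(0)+u/\phi$ for $u<0$, and $q(u)=q(1)+(u-1)/\phi$ for $u>1$. Now $q(u)-u/\phi$ is nondecreasing on $\R$, which is~(b). Since $|q|\le1$ on $[0,1]$, we also have~(c).
\end{proof}

\section{The Separation Lemma}\label{sec:separation}

This is the one step that uses Pareto optimality.

\begin{proof}[Proof of the Separation Lemma]
By symmetry, assume $f(y)>f(x)$. Put $W=Q(U)$ and $V=Q(U-T_x)$. Since $U-T_x\in R_x$, we have $x\in\PO(V)$, so~\eqref{eqn:po} gives an $i$ with $V^i(x-y)>0$. By~(b),
\[
W^i_j-V^i_j\ge\delta\ \text{ if }x^j=1,
\qquad
W^i_j-V^i_j\le-\delta\ \text{ if }x^j=0.
\]
Hence $(W^i_j-V^i_j)(x^j-y^j)\ge\delta\,|x^j-y^j|$ for every $j$. Summing over $j$ and using $x\ne y$,
\[
W^i(x-y)\ge V^i(x-y)+\delta>\delta.\qedhere
\]
\end{proof}

The proof of the Main Theorem is now complete.

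\section{Integer solutions and zero coefficients}

This section is not needed for the Main Theorem. It shows that the same argument covers two generalizations studied in~\cite{BR15}. With coefficients fixed to zero, it lowers the exponent on $n$ from $d^3+d^2+d$ to $2d$.

\begin{named}{Extension Theorem}
Let $c\ge1$ be an integer and let $\phi\ge1/2$. Allow $\calS\subseteq\{0,1,\dots,c\}^n$, and allow any of the entries of $\bV$ to be identically zero. Then $\Ex\bigl[|\PO(\bV)|\bigr]\le(17\phi c^2n^2)^d$.
\end{named}

\begin{proof}
Take $q^i_j\equiv0$ for the zero entries, and define $Q$, $R_x$, and $C$ as before. This time set $\eta=1/(2cn)$, $\delta=\eta/\phi$, and $(T_x)^i_j=\eta(2x^j-c)$. The translates $R_x+T_x$ still lie in $C$. Fix a point $U$ lying in at least one of them. In place of $z\mapsto Q(U)z$ we use the map $g\colon\calS\to\R^d$ given by
\[
g^i(z)=\sum_{j=1}^n\sum_{k=1}^{z^j}w^i_{jk},
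\qquad\text{where } w^i_{jk}=q^i_j\bigl(U^i_j-\eta(2k-1-c)\bigr)\text{ for }k\in[c].
\]

Let $x$ be any solution with $U\in R_x+T_x$, and put $V=Q(U-T_x)$. The argument of $q^i_j$ above equals $(U-T_x)^i_j+\eta(2x^j-2k+1)$. The integer $2x^j-2k+1$ is odd, has absolute value at most $2c-1$, and is positive exactly when $k\le x^j$. So~(c) gives $|w^i_{jk}|\le1+(2c-1)\delta$. For a random entry $(i,j)$, part~(b) gives
\[
w^i_{jk}\ge V^i_j+\delta\ \text{ if }k\le x^j,
\qquad
w^i_{jk}\le V^i_j-\delta\ \text{ if }k>x^j.
\]
For any $y\in\calS$, such an entry therefore contributes at least $V^i_j(x^j-y^j)+\delta|x^j-y^j|$ to $g^i(x)-g^i(y)$. A zero entry contributes $0=V^i_j(x^j-y^j)$. If $f(y)>f(x)$, take $i$ with $V^i(x-y)>0$. Then $x^j\ne y^j$ for some random entry $(i,j)$, and so $g^i(x)-g^i(y)>\delta$.

Thus the solutions whose translates contain $U$ have images under $g$ at pairwise $\ell_\infty$-distance more than $\delta$. Each $g^i$ takes values in an interval of length at most $cn(1+(2c-1)\delta)$. As in Section~\ref{sec:main}, we obtain~\eqref{eqn:volume} with
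\[
m=\lceil cn/\delta\rceil+cn(2c-1)\le2\phi c^2n^2+2c^2n\le6\phi c^2n^2.
\]
Finally, $6e<17$.
\end{proof}

Once zero coefficients are allowed, the exponent $2d$ is optimal for fixed $d$. Take $d$ independent copies of the $\Omega(n^2)$ instance of~\cite{BV04}, on disjoint blocks of $\lfloor n/d\rfloor$ variables. Let the $i$th linear objective be that of the $i$th copy. Let $f$ be a linear combination of the copies' fixed objectives, with positive weights chosen to make $f$ injective. Suppose $x$ is Pareto optimal in every block, and $y\neq x$ has $Vy\ge Vx$. Then $y$ has a smaller fixed objective in each block where it differs from $x$, so $f(y)<f(x)$. Hence $x$ is Pareto optimal, and by independence the expected number of Pareto optima is $\Omega(n^{2d})$.

\section{Conclusion}

We leave two questions open. The first is the correct exponent on $n$ when $d\ge2$ and every coefficient is random. By the example above, an argument that beats $2d$ must use the absence of zero coefficients, which ours does not.

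The second concerns higher moments. For fixed $k$ and $d$, Brunsch and R\"oglin~\cite{BR15} bound the $k$th moment by $O((\phi n^2)^{dk})$ when the densities are quasiconcave. It would be good to have a volume proof of this for all bounded densities. The difficulty is that a translation favoring one member of a $k$-tuple of solutions may hurt another.

\end{document}
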